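\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=20mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\sP}{\mathsf P}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sharp H\"older exponents for the linearization of optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how faithfully the Wasserstein distance $W_p$, $2<p<\infty$, can be represented by an $L^q$ norm. Consider the probability measures on $\R^d$, $d\ge2$, with a bounded moment of order $m>p$. The supremum of the exponents $\alpha$ for which some map $F$ into $L^q$ satisfies $W_p(\mu,\nu)\le\|F\mu-F\nu\|\le CW_p(\mu,\nu)^\alpha$ is
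\[
\frac{2(p+d)}{p(d+2)} .
\]
It depends neither on $m$ nor on $q\in[1,\infty)$. Thus $L^p$, which contains the Wasserstein space of the line isometrically, does no better than a Hilbert space in higher dimension. The optimal exponent exceeds $2/p$, whereas no linearization by transport maps exceeds $1/p$. The obstruction is a flat torus of measures built from two interlaced trees. The matching embedding reduces $W_p$ to a quadratic cost by a random conformal change of metric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Much of the work on quantitative stability of optimal transport comes from the wish to treat probability measures as vectors. If $T_\mu$ is the optimal map from a fixed source to $\mu$, a stability estimate says that $\mu\mapsto T_\mu$ is a bi-H\"older embedding \cite{MDC,DM}. For the quadratic cost and bounded targets the sharp exponents are now known. They are $1/4$ in terms of $W_1$ \cite{Mer}, and $1/3$ in terms of $W_2$ for uniform sources on convex bodies and for log-concave sources \cite{OAI,LMa,WW}. Ruan \cite{Ruan} treats moment classes through a sharp conditioning law, and Mischler and Trevisan \cite{MT} treat power costs. Letrouit and M\'erigot \cite{LM} prove that three classical embeddings of $W_p$ are bi-H\"older whenever a moment of order $m>p$ is bounded. Some such restriction is needed: for $d\ge3$ the whole Wasserstein space has no uniform embedding into $L^q$ \cite{ANN}.

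Each of these positive results concerns one particular embedding. We ask the question behind them: what is the best exponent that \emph{any} embedding can have? We answer it for every $p>2$. For the natural target $L^p$ we know of no earlier result that excludes exponents arbitrarily close to $1$.

\subsection{Problem setting}

For $m>p$ let $\mathcal M_m$ be the set of probability measures on $\R^d$ with $\int|y|^m\,d\mu\le1$. A map $F:\mathcal M_m\to L^q$ is a \emph{linearization with exponent $\alpha$} if, for some constant $C$,
\begin{equation}\label{eq:lin}
W_p(\mu,\nu)\le\|F\mu-F\nu\|_{L^q}\le C\,W_p(\mu,\nu)^\alpha,\qquad \mu,\nu\in\mathcal M_m .
\end{equation}
No other structure is imposed on $F$. When $F\mu=T_\mu$ and $q=p$, the first inequality is automatic and the second is a stability estimate. When $d=1$ and $q=p$, quantile functions give $\alpha=1$.

\subsection{Main results and organization}

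\begin{theorem}[Sharp linearization law]\label{thm:main}
Let $d\ge2$, $2<p<m<\infty$, $1\le q<\infty$, and
\[
\alpha_{p,d}=\frac{1+d/p}{1+d/2}=\frac{2(p+d)}{p(d+2)} .
\]
$(i)$ For every $0<\alpha<\alpha_{p,d}$ there is a linearization of $\mathcal M_m$ in $L^q$ with exponent $\alpha$.

$(ii)$ There is none with exponent $\alpha>\alpha_{p,d}$, even on the measures supported in a fixed cube.
\end{theorem}

For example, the optimal exponent for $W_4$ in the plane is $3/4$. As $d\to\infty$, $\alpha_{p,d}$ decreases to $2/p$.

\emph{The obstruction.} Section~\ref{sec:sharp} proves $(ii)$. Two interlaced trees carry mass and are joined by about $n^d$ turnstiles. Turning all turnstiles by small independent amounts costs about $n^{-1-d/2}$, even in $W_\infty$. Passing one unit of mass from one tree to the other costs about $n^{-1-d/p}$ in $W_p$. We show that no map into $L^q$ can tell these two sizes apart. Wires of mass were used in \cite{ANN}, and the dual lattice argument is modelled on the treatment of flat tori in \cite{KN}.

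\emph{The conformal reduction.} Section~\ref{sec:conf} proves $(i)$. At each scale we draw a random conformal metric that is large where the measure is thin. Its law depends stably on the measure, and its quadratic transport cost controls $W_p$.

\emph{The structural estimate.} The reduction needs a Hilbertian substitute for the quadratic cost on an arbitrary ground space, with a loss smaller than any power of the resolution. This is Corollary~\ref{cor:quad}, proved in Sections~\ref{sec:eq}--\ref{sec:quad}. The proof borrows the idea of linear oblivious routing \cite{ER,Zuz} and the idea of gaining stability by randomization \cite{KY}. Section~\ref{sec:conf} uses only its statement, and Section~\ref{sec:sharp} does not use it.

\emph{Comparisons.} Appendix~\ref{app} compares Theorem~\ref{thm:main} with the known embeddings.

\begin{remark}
We do not decide whether the endpoint $\alpha=\alpha_{p,d}$ is attained. We make no claim about the cost of computing the embeddings.
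\end{remark}

\section{Preliminaries}

\subsection{Notations}

Constants $c,C>0$ depend only on the fixed parameters. Let $\sigma$ be an optimal plan between two measures on $\R^d$ or on a flat torus, and let $\xi$ be the shortest displacement from $y$ to $y'$. We put $y_t=y+t\xi$ and call the law $\mu_t$ of $y_t$ a \emph{geodesic}. A dot denotes $d/dt$, and $\hat a=\dot a/a$. For a nonnegative vector $a$ with differentiable square root, the Fisher information is
\[
I(a)=\sum_i\frac{\dot a_i^2}{a_i}=4\Big\|\frac d{dt}\sqrt a\Big\|^2 .
\]
The last expression gives the meaning of $\dot a_i^2/a_i$ at zeros. We often use
\begin{equation}\label{eq:CS}
\Big(\sum_i x_i\Big)^2\Big/\sum_i a_i\le\sum_i x_i^2/a_i .
\end{equation}
In particular $I$ is subadditive, and it decreases when coordinates are merged.

\subsection{Classical embeddings}

The following facts are in \cite{WeW}. If $H$ is a Hilbert space and $0<\alpha\le1$, then $\|x-y\|_H^\alpha$ is a Hilbertian metric, and so is $\|x-y\|_{L^1}^{1/2}$. A separable Hilbert space embeds isometrically in every $L^q$. There is a map $\mathsf g$ from $H$ to the unit sphere of a Hilbert space with $\langle\mathsf g(x),\mathsf g(y)\rangle=e^{-\|x-y\|^2}$.

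We also use Matou\v sek's theorem \cite{Mat}: for $D\ge3$, every $k$-point metric space embeds in $\R^D$ with distortion at most $C_Dk^{3/D}$.

\begin{lemma}[Mixtures]\label{lem:mix}
Let $\sP_\mu$ be finite measures on a countable set, and let $X_\omega$ be Hilbert-valued maps. Put $F\mu=\big(\sqrt{\sP_\mu(\omega)}\,\mathsf g(X_\omega\mu)\big)_\omega$. Consider a path along which finitely many $\omega$ occur, $\sqrt{\sP}$ is $C^1$ and each $X_\omega$ is Lipschitz. Then for almost every $t$,
\[
\|\dot F\|^2=\tfrac14I(\sP)+2\sum_\omega\sP(\omega)\|\dot X_\omega\|^2 .
\]
Moreover, if $\delta=\|F\mu-F\nu\|$, then
\[
\|\sqrt{\sP_\mu}-\sqrt{\sP_\nu}\|\le\delta,\qquad \sP_\mu\big(\|X_\omega\mu-X_\omega\nu\|\ge\tfrac12\big)\le10\,\delta^2 .
\]
\end{lemma}

\begin{proof}
A curve of unit vectors is orthogonal to its derivative, which gives the identity. For unit vectors $u,u'$ and $a,a'\ge0$ we have $|a-a'|\le\|au-a'u'\|$, and hence $a\|u-u'\|\le2\|au-a'u'\|$. The two inequalities follow.
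\end{proof}

\section{Lengths and loads adapted to a measure}\label{sec:eq}

In Sections~\ref{sec:eq}--\ref{sec:quad} the dimension $d\ge1$ is arbitrary, $n$ is a large power of two, and measures live on $\T=(\R/n\Z)^d$. The letters $K$ and $M$ denote quantities that depend only on $n,d$, may change from line to line, and satisfy
\[
K\le e^{C(\log n)^{1/2}\log\log n},\qquad M\le e^{C(\log n)^{3/4}\log\log n}.
\]
Thus $K^{C(\log n)^{1/4}}\le M=n^{o(1)}$. Along a $W_2$-geodesic, $W$ is the distance between its endpoints.

Let $V=(\Z/n\Z)^d$, with nearest-neighbour edges $e=(e^-,e^+)\in E$ oriented along the axes. Put $\nabla f(e)=f(e^+)-f(e^-)$, and let $\partial$ be the adjoint of $\nabla$. Let $\mathcal Q$ be the set of dyadic cubes $Q$, with corner $c_Q$ and side $s_Q\in\{1,2,4,\dots,n\}$. Put $\chi_Q=(1-\dist(\cdot,Q)/s_Q)_+$.

\subsection{Local masses}

Let $A$ be a large constant, fixed in Section~\ref{sec:quad}. Let $\eta$ be the square of a smooth function, equal to $1$ on $B(0,A)$ and supported in $B(0,2A)$. For dyadic $s\le4n$ and $x\in V$ define
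\[
\mu_s(x)=n^{-d-2}+s^{-d}\int\sum_{k\in n\Z^d}\eta\Big(\frac{y-x+k}s\Big)d\mu(y),\qquad \mu_Q=s_Q^d\,\mu_{4s_Q}(c_Q).
\]
These numbers lie in $[n^{-d-2},C]$. Bounded overlap gives
\begin{equation}\label{eq:massum}
\sum_{x:\,\chi_Q(x)>0}\mu_s(x)\le C\mu_Q\qquad(s\le s_Q).
\end{equation}
Since $|\nabla\eta|^2\le C\eta$, the Cauchy--Schwarz inequality gives, along a geodesic,
\begin{equation}\label{eq:masspeed}
\sum_{s,x}s^2\mu_s(x)\hat\mu_s(x)^2+\sum_Qs_Q^2\mu_Q\hat\mu_Q^2\le KW^2 .
\end{equation}

\subsection{A smooth metric on the lattice}

Shortest paths do not depend smoothly on the edge lengths, so we regularize them. Put $\zeta=n^{-2d-5}$ and $\psi(t)=\int_0^{|t|}\log(1+r/\zeta)\,dr$. For $\ell\in(0,\infty)^E$ let
\[
\Delta(x,y)=\min\Big\{\sum_e\ell_e\psi(\gamma_e):\partial\gamma=\delta_x-\delta_y\Big\}.
\]
Denote the minimizer by $\gamma^{xy}$, and put $\bar\gamma^{xy}=\psi(\gamma^{xy})+\zeta$.

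\begin{lemma}\label{lem:metric}
$\Delta$ is a metric on $V$. It is concave and $C^2$ in $\ell$, with $\partial\Delta/\partial\ell_e=\psi(\gamma_e)$. We have $\Delta(e^-,e^+)\le C\ell_e\log n$ and $c|\gamma|\le\bar\gamma\le C\log n$. When $\ell$ varies,
\[
\sum_e\ell_e\frac{\dot\gamma_e^2+\dot{\bar\gamma}_e^2}{\bar\gamma_e}\le K\sum_e\ell_e\bar\gamma_e\hat\ell_e^2 .
\]
\end{lemma}

\begin{proof}
Since $\psi''=1/(|t|+\zeta)>0$, the minimizer is unique and $C^1$ in $\ell$. The value $\Delta$ is a minimum of linear functions of $\ell$, and the envelope theorem gives its derivative. The minimizer contains no directed cycle, so $|\gamma|\le1$. On that range $|\psi'|\le C\log n$ and $c(|t|+\zeta)\le\psi+\zeta\le C(|t|+\zeta)\log n$.

The flow $\ell\psi'(\gamma)$ is a gradient and $\partial\dot\gamma=0$. Hence $\sum\ell\psi''(\gamma)\dot\gamma^2=-\sum\ell\hat\ell\psi'(\gamma)\dot\gamma$, and Cauchy--Schwarz gives the displayed bound.

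For the triangle inequality we use duality:
\[
\Delta(x,z)=\max_f\Big\{f(x)-f(z)-\sum_e\ell_e\psi^*(\nabla f(e)/\ell_e)\Big\}.
\]
By truncation we may assume $f(z)\le f\le f(x)$. Then $f_1=\max(f,f(y))$ and $f_2=\min(f,f(y))$ satisfy $|\nabla f_1|+|\nabla f_2|=|\nabla f|$. The function $\psi^*$ is even and superadditive on $[0,\infty)$. Testing $\Delta(x,y)$ with $f_1$ and $\Delta(y,z)$ with $f_2$ finishes the proof.
\end{proof}

Put $b=e^{\sqrt{\log n}}$ and $h_k=b^kn^{-d-3}$. Let $\kappa\le C\sqrt{\log n}$ be the first index with $h_\kappa\ge n^3$. Define Markov kernels on $V$ by
\[
P_k(x,y)=\frac{e^{-\Delta(x,y)/h_k}}{\sum_{y'}e^{-\Delta(x,y')/h_k}}\quad(0\le k<\kappa),\qquad P_\kappa(x,y)=n^{-d},
\]
and put
\[
\Gamma_k(x,e)=\sum_yP_k(x,y)\gamma^{xy}_e,\qquad\bar\Gamma_k(x,e)=\sum_yP_k(x,y)\bar\gamma^{xy}_e .
\]
The flow $\Gamma_k(x,\cdot)$ has divergence $\delta_x-P_k(x,\cdot)$, and $|\Gamma_k|\le C\bar\Gamma_k$.

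\begin{lemma}\label{lem:kernel}
Assume $\ell\le Cn$, and let $v_k(x)^2=h_k^{-1}\sum_e\ell_e\bar\Gamma_k(x,e)\hat\ell_e^2$. Then
\begin{gather}
\sum_e\ell_e\bar\Gamma_k(x,e)\le Kh_k,\label{eq:cost}\\
\sum_y\frac{\dot P_k(x,y)^2}{P_k(x,y)}+\frac1{h_k}\sum_e\ell_e\frac{\dot\Gamma_k(x,e)^2+\dot{\bar\Gamma}_k(x,e)^2}{\bar\Gamma_k(x,e)}\le Kv_k(x)^2.\label{eq:kspeed}
\end{gather}
\end{lemma}

\begin{proof}
Fix $k,x$ and write $\mathbb E$ for the average over $y\sim P_k(x,\cdot)$. For $k<\kappa$ we have $P_k\le e^{-\Delta/h_k}$, and for $k=\kappa$ we have $\Delta\le h_k$. Split the average at $\Delta=Ch_k\log n$ and use $\bar\Gamma_k\ge\zeta$. This gives
\[
\mathbb E(1+\Delta/h_k)\le K,\qquad \mathbb E\big[(1+\Delta/h_k)^2\bar\gamma_e\big]\le K\bar\Gamma_k(x,e).
\]
Since $\sum\ell\bar\gamma\le\Delta+h_0$, we obtain \eqref{eq:cost}. Next, $\dot\Delta^2\le\Delta\sum\ell\bar\gamma\hat\ell^2$. Also $\hat P_k=(\mathbb E\dot\Delta-\dot\Delta)/h_k$ for $k<\kappa$, and $\hat P_\kappa=0$. Therefore
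\[
\mathbb E\big[(1+\Delta/h_k)\hat P_k^2\big]\le Kv_k(x)^2 .
\]
By \eqref{eq:CS}, $(\dot\Gamma_k^2+\dot{\bar\Gamma}_k^2)/\bar\Gamma_k\le C\,\mathbb E[\hat P_k^2\bar\gamma+(\dot\gamma^2+\dot{\bar\gamma}^2)/\bar\gamma]$. Multiply by $\ell_e/h_k$, sum over $e$, and apply Lemma~\ref{lem:metric}.
\end{proof}

\subsection{The equilibrium}

Let $\pi_0=n^{-2d-4}$. Call a vector $\pi$ indexed by $V\sqcup\mathcal Q$ \emph{admissible} if its entries are at least $\pi_0$ and $\|\pi\|_1\le n^{d+4}$. Given numbers $g_Q\in(0,s_Q)$, define lengths and loads by
\begin{gather}
\ell(x)=\sum_Qg_Q\chi_Q(x),\qquad\ell_e=\ell(e^-),\qquad L_e=\frac{\pi_{e^-}}{\ell_e}+\sum_{k,x}\frac{\pi_x}{h_k}\bar\Gamma_k(x,e),\label{eq:load}\\
L_Q=\frac{\pi_Q}{g_Q}+\sum_e\chi_Q(e^-)L_e,\qquad z_e=\ell_eL_e,\qquad Z_Q=g_QL_Q .\notag
\end{gather}
The function $\ell(\cdot)$ on $\T$ is at most $Cn$ and is $C\log n$-Lipschitz. We choose $g$ so that lengths grow where the load is large compared with the available mass:
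\begin{equation}\label{eq:equil}
L_Q=\frac{\mu_Qg_Q}{1-g_Q/s_Q}\qquad(Q\in\mathcal Q).
\end{equation}

\begin{proposition}\label{prop:equil}
For admissible $\pi$, equation \eqref{eq:equil} has a unique solution, which is $C^1$ in $\pi$ and $(\mu_Q)$. It satisfies $\ell_e\ge h_0$ and $\sum z_e\le\sum Z_Q\le K\|\pi\|_1$. When $\pi$ varies and $\mu$ follows a geodesic,
\begin{equation}\label{eq:espeed}
\sum_QZ_Q\hat g_Q^2+\sum_ez_e(\hat\ell_e^2+\hat L_e^2)+\sum_{k,x}\pi_xv_k(x)^2\le K\big(I(\pi)+W^2\big).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{1}. For $k<\kappa$, the number $\bar\Gamma_k(x,e)/h_k$ is the $\ell_e$-derivative of the concave function
\[
-\log\sum_ye^{-\Delta(x,y)/h_k}+\zeta\|\ell\|_1/h_k .
\]
For $k=\kappa$, replace the first term by the mean of $\Delta(x,\cdot)/h_\kappa$. Sum these functions with weights $\pi_x$, and add $\sum_e\pi_{e^-}\log\ell_e+\sum_Q\pi_Q\log g_Q$. The result is a concave $C^2$ function $\mathcal J(g)$ with gradient $(L_Q)$. Thus \eqref{eq:equil} characterizes the maximizer of
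\[
\mathcal J(g)-\sum_Q\mu_Q\int_0^{g_Q}\frac{t\,dt}{1-t/s_Q}.
\]
This function has a negative definite Hessian and tends to $-\infty$ at the boundary. Existence, uniqueness and smoothness follow.

For a unit cube, either $g_Q\ge1/2$ or $2g_Q^2\mu_Q\ge Z_Q\ge\pi_0$. Hence $\ell_e\ge h_0$. For fixed $g$, each $Z_Q$ is a linear form $\sum_aZ_{Q,a}\pi_a$ with nonnegative coefficients, and $\sum_QZ_{Q,a}\le K$ by \eqref{eq:cost}. This bounds $\sum Z_Q$.

\textbf{2}. Put $U^2=\sum Z_Q\hat g_Q^2/(1-g_Q/s_Q)$. Differentiating \eqref{eq:equil} gives $\hat L_Q=\hat\mu_Q+\hat g_Q/(1-g_Q/s_Q)$, so
\[
U^2=\sum_Q\dot g_Q\dot L_Q-\sum_QZ_Q\hat g_Q\hat\mu_Q .
\]
By concavity of $\mathcal J$, the first sum is at most $\sum_{Q,a}Z_{Q,a}|\hat g_Q||\dot\pi_a|\le U\sqrt{KI(\pi)}$. Since $Z_Q(1-g_Q/s_Q)=g_Q^2\mu_Q\le s_Q^2\mu_Q$, the second sum has modulus at most $KUW$ by \eqref{eq:masspeed}. Thus $U^2\le K(I(\pi)+W^2)$.

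By \eqref{eq:CS} and \eqref{eq:load}, $\sum\pi_xv_k(x)^2\le\sum z_e\hat\ell_e^2\le U^2$. Finally apply \eqref{eq:CS} to the terms of $L_e$. With \eqref{eq:cost}, \eqref{eq:kspeed} and $\pi_{e^-}\le z_e$, this bounds $\sum z_e\hat L_e^2$.
\end{proof}

\subsection{A ladder of equilibria}

Put $B=e^{(\log n)^{3/4}}$, and let $J\le C(\log n)^{1/4}$ be the first integer with $B^J\pi_0\ge n^3$.

\begin{proposition}\label{prop:ladder}
Each $\mu$ determines admissible vectors $\pi^0,\dots,\pi^J$, which are $C^1$ along geodesics, whose equilibria have the following properties.

$(a)$ At each level, $\sum_{e\ni x}z_e+\sum_k(\pi P_k)_x\le K\pi_x$.

$(b)$ $\ell^j\le K\ell^{j+1}$. At consecutive levels, each of $\ell_e,L_e,z_e$ changes by a factor at most $M$.

$(c)$ At each level, $\min(s,\ell_e)^2\mu_s(e^-)\le Kz_e$ for dyadic $s\le\max(1,\ell_e/(C_1\log n))$, where $C_1=C_1(d)$.

$(d)$ $\ell^0\le1$, $\sum z_e^0\le1$ and $z^J_e\ge n^3$.

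$(e)$ At each level, the left side of \eqref{eq:espeed} is at most $KW^2$.
\end{proposition}

\begin{proof}
\textbf{1}. Given an equilibrium, define a vector $\mathcal O$ by $\mathcal O_Q=Z_Q$ and
\[
\mathcal O_x=\sum_{e\ni x}z_e+\sum_k(\pi P_k)_x+\sum_{Q:\,\chi_Q(x)>0}\ \sum_{s\le s_Q}\frac{s^2g_Q^2}{s^2+g_Q^2}\,\mu_s(x).
\]
We claim that there is $K_1$ of type $K$ such that, for all admissible $\pi$,
\[
\|\mathcal O\|_1\le K_1\|\pi\|_1,\qquad I(\mathcal O)\le K_1\big(I(\pi)+W^2\big).
\]
For the last term of $\mathcal O_x$, use \eqref{eq:massum}, \eqref{eq:masspeed}, $g_Q^2\mu_Q\le Z_Q$ and \eqref{eq:espeed}. For $\pi P_k$, use \eqref{eq:kspeed} and \eqref{eq:espeed}. For $z_e$ and $Z_Q=\pi_Q+\sum_eg_Q\chi_Q(e^-)L_e$, use \eqref{eq:CS} and \eqref{eq:espeed}.

\textbf{2}. Let $\mathbf 1$ be the vector of ones. Consider the system
\[
\pi^j=B^j\pi_0\mathbf 1+\frac{\mathcal O^{j-1}+\mathcal O^j+\mathcal O^{j+1}/B}{6K_1},\qquad0\le j\le J,
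\]
where terms with an index out of range are omitted. The right side preserves the set defined by $\pi^j\ge B^j\pi_0\mathbf 1$ and $\|\pi^j\|_1\le2B^j\pi_0\|\mathbf 1\|_1$ for all $j$. This set consists of admissible vectors, and it is closed and convex in the variables $\sqrt{\pi^j}$. For fixed $\mu$, the right side multiplies $\sum_jI(\pi^j)$ by at most $1/2$. It is therefore a contraction in those variables. Its fixed point is $C^1$ along geodesics by the implicit function theorem, and $\sum_jI(\pi^j)\le KW^2$. This proves $(e)$.

\textbf{3}. Property $(a)$ is immediate. Since $z_e\ge\pi_{e^-}$ and $Z_Q\ge\pi_Q$, we have $z^j\le Kz^{j+1}$ and $z^{j+1}\le KBz^j$, and the same for $Z$. By \eqref{eq:equil}, $Z_Q/g_Q^2$ increases with $g_Q$. Hence $g^j\le Kg^{j+1}$ and $g^{j+1}\le KBg^j$, which proves $(b)$.

For $(c)$, some $Q$ with $\chi_Q(e^-)>0$ has $g_Q\ge\ell_e/(C_1\log n)$. Then $s\le s_Q$, and the corresponding term of $\mathcal O_{e^-}$ gives the bound. For $(d)$, note that $\sum Z_Q^0\le Kn^{-d-4}$. Therefore $(g_Q^0)^2\le Z_Q^0/\mu_Q\le Kn^{-2}$.
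\end{proof}

\section{A stable linear routing}

We fix one level of the ladder. The next matrix reroutes a flow in a way that depends only on its divergence.

\begin{proposition}\label{prop:route}
There are $E\times E$ matrices $S$ and $\bar S>0$, which are $C^1$ along geodesics, with $|S|\le\bar S$. We have $\partial S\phi=\partial\phi$, and $S\phi$ depends only on $\partial\phi$. Moreover
\begin{gather}
\sum_e\ell_e\bar S_{ee'}\le K\ell_{e'},\qquad\sum_{e'}\bar S_{ee'}L_{e'}\le KL_e,\label{eq:schur}\\
\sum_{e,e'}\ell_eL_{e'}\frac{\dot S_{ee'}^2+\dot{\bar S}_{ee'}^2}{\bar S_{ee'}}\le KW^2.\label{eq:Sspeed}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{1}. \emph{Smoothing.} Call $f>0$ $a$-regular if $\log f$ is $a$-Lipschitz for $\Delta$. Each $P_k(\cdot,y)$ is $2/h_k$-regular. Suppose that $f$ is $a$-regular and $ah_i\le(\log n)^{-2}$. Splitting at $\Delta=Ch_i\log n$ gives
\begin{equation}\label{eq:smooth}
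\sum_yP_i(x,y)|f(y)-f(x)|^2\le(Cah_i\log n)^2f(x)^2 .
\end{equation}
Hence $|P_if-f|\le C(ah_i\log n)f$. It follows that $P_if$ is $Ca\log n$-regular. Indeed, for $\Delta(x,x')\ge h_i$ use the last bound. For $\Delta(x,x')\le h_i$, use \eqref{eq:smooth} together with
\[
|P_i(x,y)-P_i(x',y)|\le Ch_i^{-1}\Delta(x,x')P_i(x,y).
\]
Now let $i\le k<\kappa$. Since $b$ exceeds every power of $\log n$, induction shows that $P_i\cdots P_k(\cdot,y)$ is $2(C\log n)^{k-i}/h_k$-regular and within a factor $2$ of $P_k(\cdot,y)$.

\textbf{2}. \emph{The matrices.} Put $P_{-1}=\mathrm{Id}$, $h_{-1}=h_0$ and $\bar P_k(e,y)=P_k(e^-,y)+P_k(e^+,y)$. For $-1\le k<\kappa$ let $G_k(e,\cdot)=(\delta_{e^+}-\delta_{e^-})P_0\cdots P_k$. By Step 1,
\begin{equation}\label{eq:G}
|G_k(e,y)|\le K\ell_eh_k^{-1}\bar P_k(e,y).
\end{equation}
Define
\[
S_{ee'}=\sum_{k=0}^\kappa\sum_xG_{k-1}(e',x)\Gamma_k(x,e),\qquad
\bar S_{ee'}=K\ell_{e'}\sum_{k=0}^\kappa\frac1{h_k}\sum_x\bar P_{k-1}(e',x)\bar\Gamma_k(x,e),
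\]
with $K$ large enough that $|S|\le\bar S$. The divergences telescope and $G_{\kappa-1}P_\kappa=0$, so $\partial S\phi=\partial\phi$. Clearly $S\phi$ depends only on $\partial\phi$. The first bound in \eqref{eq:schur} follows from \eqref{eq:cost}. Proposition~\ref{prop:ladder}$(a)$ gives
\begin{equation}\label{eq:zP}
\sum_{e'}z_{e'}\bar P_{k-1}(e',x)\le K\pi_x .
\end{equation}
The second bound in \eqref{eq:schur} follows from this and \eqref{eq:load}.

\textbf{3}. \emph{The speed of $G_k$.} We have $\dot G_k=\sum_{i=0}^kG_{i-1}R_i$, where $R_i=\dot P_iP_{i+1}\cdots P_k$. We claim that
\[
\sum_y\frac{R_i(x,y)^2}{P_k(x,y)}\le K\Big(\frac{h_i}{h_k}\Big)^2v_i(x)^2 .
\]
For $i=k$ this is \eqref{eq:kspeed}. For $i<k$ the rows of $\dot P_i$ sum to zero. So \eqref{eq:smooth} and \eqref{eq:kspeed} give $|R_i(x,y)|\le K(h_i/h_k)v_i(x)P_k(x,y)$, which proves the claim.

Step 1 also gives $\bar P_{i-1}P_k\le2\bar P_k$. Using \eqref{eq:G}, \eqref{eq:CS} and $h_i\le bh_{i-1}$, we obtain
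\[
\sum_y\frac{\dot G_k(e,y)^2}{\bar P_k(e,y)}\le K\frac{\ell_e^2}{h_k^2}\sum_{i\le k}\sum_x\bar P_{i-1}(e,x)v_i(x)^2 .
\]

\textbf{4}. Apply \eqref{eq:CS} to the sums defining $S$ and $\bar S$. The derivative falls on one of $G_{k-1}$, $\bar P_{k-1}$, $\Gamma_k$, $\bar\Gamma_k$, $\ell_{e'}$. By Step 3 and Lemma~\ref{lem:kernel}, the left side of \eqref{eq:Sspeed} is at most
\[
K\sum_{e'}z_{e'}\Big(\hat\ell_{e'}^2+\sum_k\sum_x\big(\bar P_{-1}+\bar P_{k-1}\big)(e',x)\,v_k(x)^2\Big).
\]
This is at most $KW^2$ by \eqref{eq:zP} and Proposition~\ref{prop:ladder}$(e)$.
\end{proof}

\section{The sampling estimate}

The coefficients of $S$ depend on $\mu$. We now convert linear functionals with variable coefficients into random functionals with fixed coefficients.

Consider a finite acyclic directed graph of depth at most $C(\log n)^{1/4}$, independent of $\mu$. Each node $u$ carries numbers $\ell_u,L_u>0$, and we put $z_u=\ell_uL_u$. Each arc $uu'$ carries numbers $A^\pm_{uu'}\ge0$, and we put $\bar A=A^++A^-$. These numbers depend on $\mu$, and their square roots are $C^1$ along geodesics. Each leaf carries a fixed functional $f_u$, given by integration of a smooth function. At the other nodes we define
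\[
f_u=\sum_{u'}(A^+_{uu'}-A^-_{uu'})f_{u'} .
\]
The functional $f_u$ is always formed with the coefficients of the current measure $\mu$. We assume
\begin{gather}
\sum_u\ell_u\bar A_{uu'}\le K\ell_{u'},\qquad\sum_{u'}\bar A_{uu'}L_{u'}\le ML_u,\label{eq:H1}\\
\sum_uz_u(\hat\ell_u^2+\hat L_u^2)+\sum_{u,u',\pm}\ell_uL_{u'}\frac{(\dot A^\pm_{uu'})^2}{A^\pm_{uu'}}\le MW^2,\label{eq:H2}\\
\sum_u\frac{\ell_u}{L_u}f_u(\dot\mu)^2\le MW^2.\label{eq:H3}
\end{gather}
Only the constant $K$ in \eqref{eq:H1} will be raised to the power of the depth.

\begin{lemma}[Sampling]\label{lem:sample}
There is a map $\Phi$ into a separable Hilbert space with $\|\Phi\mu-\Phi\nu\|\le MW_2(\mu,\nu)$ and the following property. If $\delta=\|\Phi\mu-\Phi\nu\|$, then $\|\sqrt{z(\mu)}-\sqrt{z(\nu)}\|\le\delta$, and with all coefficients taken at $\mu$,
\begin{equation}\label{eq:excess}
\sum_u\ell_u\big(|f_u(\mu-\nu)|-L_u\big)_+\le M\delta^2+M\sum_{u\text{ leaf}}\ell_u\big(|f_u(\mu-\nu)|-L_u/4\big)_+ .
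\end{equation}
\end{lemma}

\begin{proof}
\textbf{1}. \emph{Random trees.} Choose $\vartheta\ge0$, supported in $(1/2,2)$, with smooth square root and $\sum_{a\in2^{\Z}}\vartheta(a/t)=1$ for all $t>0$. A \emph{label} is a pair $(u,a)$ with $a\in2^{\Z}$. Write $\vartheta_{u,a}=\vartheta(a/L_u)$. Fix an integer $N\in[8M,9M]$, where $M$ is the constant in \eqref{eq:H1}.

A label $(u,a)$ with $u$ not a leaf has $N$ independent children. Each child is the label $(u',a')$ with sign $\pm$ with probability
\[
\frac{A^\pm_{uu'}\,a'\,\vartheta_{u',a'}}{Na},
\]
and is empty otherwise. By \eqref{eq:H1}, the empty child has probability at least $1/2$. Put $X_{u,a}=f_u/a$ at a leaf. At other nodes let $X_{u,a}$ be the signed sum of the functionals of the children. By induction, $\mathbb EX_{u,a}=f_u/a$.

Give the root label $(u,a)$ the weight $z_u\vartheta_{u,a}$. This defines a finite measure $\sP_\mu$ on labelled trees. A tree $\omega$ determines its functional $X_\omega$ without reference to $\mu$. Let $\Phi$ be the map of Lemma~\ref{lem:mix}. The marginal of $\sP_\mu$ on the root node is $z(\mu)$, which gives the bound on $\sqrt z$.

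\textbf{2}. \emph{Counting labels.} Let $T_{u,a}$ be the $\sP_\mu$-integral of the number of occurrences of $(u,a)$. Then
\[
T_{u',a'}=z_{u'}\vartheta_{u',a'}+\sum_{u,a}T_{u,a}\bar A_{uu'}\frac{a'}a\vartheta_{u',a'} .
\]
Suppose $T_{u,a}\le\Lambda z_u\vartheta_{u,a}$ for all parents $u$ of $u'$. Then \eqref{eq:H1} gives the same bound at $u'$, with $1+4K\Lambda$ in place of $\Lambda$. By the assumption on the depth,
\begin{equation}\label{eq:T}
T_{u,a}\le Mz_u\vartheta_{u,a}.
\end{equation}

\textbf{3}. \emph{The Lipschitz bound.} By the chain rule for Fisher information, $I(\sP)$ is the information of the root weights plus the sum over $(u,a)$ of $NT_{u,a}$ times the information of one child. By \eqref{eq:CS}, the empty child contributes no more than all the others together. Thus $N$ times the information of one child is at most
\[
\frac Ca\sum_{u',\pm}L_{u'}\Big(\frac{(\dot A^\pm_{uu'})^2}{A^\pm_{uu'}}+A^\pm_{uu'}\hat L_{u'}^2\Big).
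\]
Now \eqref{eq:T}, \eqref{eq:H1} and \eqref{eq:H2} give $I(\sP)\le MW^2$.

By independence, $\mathbb EX_{u,a}(\dot\mu)^2$ is at most $f_u(\dot\mu)^2/a^2$ plus the sum of the second moments of the children. Iterating, and using \eqref{eq:T} and \eqref{eq:H3}, we get
\[
\sum_\omega\sP(\omega)X_\omega(\dot\mu)^2\le\sum_{u,a}T_{u,a}\frac{f_u(\dot\mu)^2}{a^2}\le MW^2 .
\]
Lemma~\ref{lem:mix} gives the Lipschitz bound.

\textbf{4}. \emph{The excess.} Evaluate all functionals at $\mu-\nu$, and put $e_{u,a}=\mathbb E(|X_{u,a}|-\frac12)_+$. By Jensen's inequality, the left side of \eqref{eq:excess} is at most $2\sum z_u\vartheta_{u,a}e_{u,a}$. If $X$ is a signed sum of $N$ numbers $X_i$, then
\[
(|X|-\tfrac12)_+\le\tfrac N2\,1_{\{|X|>1/2\}}+\sum_i(|X_i|-\tfrac12)_+ .
\]
Iterating down the tree and using \eqref{eq:T}, we obtain
\[
\sum_{u,a}z_u\vartheta_{u,a}e_{u,a}\le M\,\sP_\mu\big(|X_\omega|>\tfrac12\big)+M\sum_{u\text{ leaf},\,a}z_u\vartheta_{u,a}e_{u,a}.
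\]
The first term is at most $M\delta^2$ by Lemma~\ref{lem:mix}. At a leaf, $e_{u,a}\le2L_u^{-1}(|f_u|-L_u/4)_+$. This proves \eqref{eq:excess}.
\end{proof}

\section{The structural estimate for the quadratic cost}\label{sec:quad}

\begin{theorem}\label{thm:quad}
There is a map $\Phi$ from the probability measures on $\T$ to a separable Hilbert space such that
\[
\|\Phi\mu-\Phi\nu\|\le W_2(\mu,\nu)\le M\big(\|\Phi\mu-\Phi\nu\|+1\big).
\]
\end{theorem}

\begin{proof}
\textbf{1}. \emph{Multiscale flows.} For each dyadic $s\le n$, take a smooth partition of unity $(\varphi_Q)_{s_Q=s}$, with $\varphi_Q$ supported within distance $s$ of $Q$ and $|\nabla\varphi_Q|\le C/s$. Let $1^Q$ be the uniform probability on $Q\cap V$, and put $k_s\mu=\sum_{s_Q=s}\mu(\varphi_Q)1^Q$.

If $Q,Q'$ have sides $s$ or $2s$ and lie within distance $Cs$, then $1^Q-1^{Q'}$ is the divergence of a flow $\phi_{QQ'}$ of size $O(s^{1-d})$, supported within distance $Cs$ of them. It is obtained by averaging in one coordinate at a time. For $s<n$ put
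\[
D_s\mu=\sum_{s_Q=s,\ s_{Q'}=2s}\mu(\varphi_Q\varphi_{Q'})\phi_{QQ'},\qquad\text{so that}\qquad\partial D_s\mu=k_s\mu-k_{2s}\mu .
\]
Then $D_s\mu(e)=\int\mathcal K_s(e,y)\,d\mu(y)$ with $|\mathcal K_s|+s|\nabla_y\mathcal K_s|\le C_0s^{1-d}$. Enlarging $C_0=C_0(d)$, we may assume that all flows $\phi_{QQ'}$ between cubes whose cutoffs meet a neighbourhood of $y$ are supported within distance $C_0s$ of $y$. We fix $A=100C_0$. Then $|D_s\mu(e)|\le C_0s\mu_s(e^-)$, and along a geodesic
\begin{equation}\label{eq:Dspeed}
\sum_{s,e}D_s\dot\mu(e)^2/\mu_s(e^-)\le KW^2 .
\end{equation}

\textbf{2}. \emph{The graph.} Let $\tau=C_*\log n$, with $C_*$ a large constant. Let $\theta$ be smooth, equal to $0$ on $(0,1]$ and to $\pi/2$ on $[2,\infty)$. Put
\[
w_s^j(e)=\sin^2\theta(\tau s/\ell_e^j)\quad(0\le j\le J),\qquad w_s^{J+1}=0 .
\]
By Proposition~\ref{prop:ladder}$(d)$, $w^0_s=1$. Define flow-valued functionals by $\phi^{J+1}=0$ and
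\[
\tilde\phi^j=\phi^{j+1}+\sum_s(w_s^j-w_s^{j+1})D_s,\qquad\phi^j=S^j\tilde\phi^j .
\]
Then $\partial\phi^j=\partial\sum_sw_s^jD_s$. In particular $\partial\phi^0(\mu-\nu)=k_1(\mu-\nu)$.

The nodes of the graph are the coordinates $\phi^j_e$ and $\tilde\phi^j_e$, with weights $(\ell_e^j,L_e^j)$. The leaves are the coordinates $D_s(e)$, with $\ell=s$ and $L=12C_0s\mu_s(e^-)$. On the arcs from $\phi^j$ to $\tilde\phi^j$ take $A^\pm=\bar S^j\pm S^j/2$. From $\tilde\phi^j_e$ to $\phi^{j+1}_e$ take $A^+=1$ and $A^-=0$. From $\tilde\phi^j_e$ to $D_s(e)$ take $A^+=w_s^j(1-w_s^{j+1})$ and $A^-=w_s^{j+1}(1-w_s^j)$.

Suppose that one of the last two coefficients is nonzero. We claim that
\begin{equation}\label{eq:leaf}
\ell_e^j\le Ks,\qquad s^2\mu_s(e^-)\le Mz_e^j,\qquad s\mu_s(e^-)\le ML_e^j .
\end{equation}
For $j<J$, the number $\tau s$ exceeds one of $\ell_e^j,\ell_e^{j+1}$ and is less than twice the other. So the first two bounds follow from Proposition~\ref{prop:ladder}$(b),(c)$. For $j=J$ they follow from $\tau s>\ell_e^J$ and $(d)$. They imply the third bound.

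Now \eqref{eq:H1} follows from \eqref{eq:schur}, Proposition~\ref{prop:ladder}$(b)$ and \eqref{eq:leaf}. On the arcs to leaves, $(\dot A^\pm)^2/A^\pm\le C((\hat\ell^j_e)^2+(\hat\ell^{j+1}_e)^2)$. So \eqref{eq:H2} follows from \eqref{eq:masspeed}, \eqref{eq:Sspeed}, \eqref{eq:leaf} and Proposition~\ref{prop:ladder}$(b),(e)$.

\textbf{3}. \emph{The energy bound \eqref{eq:H3}.} For the leaves this is \eqref{eq:Dspeed}. For $\tilde\phi^j$ it follows from the bounds for $\phi^{j+1}$ and the leaves, by \eqref{eq:leaf} and Proposition~\ref{prop:ladder}$(b)$. It remains to treat $\phi^j$, and we drop the index $j$.

By \eqref{eq:schur} and Schur's test, $S$ has norm at most $K$ for the energy $\sum\ell_e\phi_e^2/L_e$. Since $S$ sees only divergences, it suffices to find some flow of energy at most $KW^2$ with the same divergence as $\sum_sw_sD_s\dot\mu$. By duality, it suffices to prove for each $f:V\to\R$ that
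\begin{equation}\label{eq:dualH}
\int|\nabla H|^2d\mu\le K\sum_e\frac{L_e}{\ell_e}\nabla f(e)^2,\qquad\text{where}\quad H(y)=\sum_{s,e}w_s(e)\nabla f(e)\mathcal K_s(e,y).
\end{equation}
Fix $y$ and put $\varsigma(y)=\max(1,\ell(y)/\tau)$. Recall that $\ell(\cdot)$ is $C\log n$-Lipschitz and $C_*$ is large. On the edges within distance $C_0s$ of $y$, we therefore have $w_s=0$ if $\tau s\le\ell(y)/2$, and $w_s=1$ if $\tau s\ge4\ell(y)$.

Let $s_1\le8\varsigma(y)$ be the first dyadic scale of the second kind. Near $y$, the terms with $s\ge s_1$ telescope to $\sum_{s_Q=s_1}\varphi_Q\langle f,1^Q\rangle$ plus a constant. The gradient of this sum involves only the differences $\langle f,1^Q-1^{Q'}\rangle=\langle\nabla f,\phi_{QQ'}\rangle$ for nearby cubes. At most four other scales contribute, and they are comparable to $\varsigma(y)$. Hence
\[
|\nabla H(y)|^2\le C\varsigma(y)^{-d}\sum_{|e^--y|\le8C_0\varsigma(y)}\nabla f(e)^2 .
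\]
For these edges, $\varsigma(e^-)$ is within a factor $2$ of $\varsigma(y)$. Let $s(e)$ be the largest dyadic number at most $\varsigma(e^-)$. Integrating in $y$ gives $\int|\nabla H|^2d\mu\le C\sum_e\mu_{s(e)}(e^-)\nabla f(e)^2$. Since $\min(s(e),\ell_e)\ge\ell_e/(2\tau)$, Proposition~\ref{prop:ladder}$(c)$ proves \eqref{eq:dualH}.

\textbf{4}. \emph{Decomposition of $\mu-\nu$.} Let $\Phi$ and $\delta$ be as in Lemma~\ref{lem:sample}. Take all coefficients at $\mu$, and evaluate all functionals at $\mu-\nu$. We can write $D_s=D_s'+D_s''$ with
\[
|D_s'(e)|\le3C_0s\mu_s(e^-),\qquad|D_s''(e)|\le C_0s\,(\nu_s-2\mu_s)_+(e^-).
\]
Since $(y-2x)_+\le2(\sqrt y-\sqrt x)^2$, the bound on $\sqrt z$ at the leaves gives $\sum_{s,e}s|D_s''(e)|\le C\delta^2$. Write $\phi^j=\phi'^j+\phi''^j$, where $\phi'^j$ is $\phi^j$ truncated to $[-L^j,L^j]$. By \eqref{eq:excess}, $\sum_{j,e}\ell^j_e|\phi''^j_e|\le M\delta^2$. Define
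\[
\Psi^j=\phi''^j-S^j\Big(\phi''^{j+1}+\sum_s(w_s^j-w_s^{j+1})D_s''\Big)=S^j\Big(\phi'^{j+1}+\sum_s(w_s^j-w_s^{j+1})D_s'\Big)-\phi'^j .
\]
By \eqref{eq:schur} and \eqref{eq:leaf}, the first expression gives $\sum_e\ell^j_e|\Psi^j_e|\le M\delta^2$, and the second gives $|\Psi^j|\le ML^j$. Summing the divergences of the first expression, we find
\begin{equation}\label{eq:decomp}
k_1(\mu-\nu)=\partial\Big(\phi'^0+\sum_j\Psi^j+\sum_sD_s''\Big).
\end{equation}

\textbf{5}. \emph{A test function.} Let $\sigma$ be optimal between $\mu$ and $\nu$, and $W=W_2(\mu,\nu)$. Take continuous Kantorovich potentials with $u(y)-v(y')\le|y-y'|^2/2$, and with equality on the support of $\sigma$. Consider the Moreau envelope
\[
f(x)=\min_{x'}\{v(x')+|x-x'|^2\}.
\]
Then $u\le f\le v$, so $\int f\,d(\mu-\nu)\ge W^2/2$. Let $x'$ attain the minimum, and let $(y,y')$ lie in the support of $\sigma$. Then
\[
|x-x'|^2\le|x-y'|^2+v(y')-v(x')\le|x-y'|^2+\tfrac12|y-x'|^2 .
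\]
So the local Lipschitz constant of $f$ at $x$ is at most $C(|x-y|+|y-y'|)$. It follows that
\begin{equation}\label{eq:grad}
|\nabla f(e)|\le C(1+|e^--y|+|y-y'|),\qquad W^2/2\le\langle f,k_1(\mu-\nu)\rangle+C(1+W).
\end{equation}
The first bound also holds with $|e^--y'|$ in place of $|e^--y|$. We claim that for $\Lambda\ge C$, at every level and every scale $s$,
\begin{equation}\label{eq:bad}
\sum_{|\nabla f(e)|>\Lambda\ell_e}|\nabla f(e)|L_e\ +\sum_{|\nabla f(e)|>\Lambda s}|\nabla f(e)|\,s\nu_s(e^-)\le\frac K\Lambda(W^2+1).
\end{equation}
In the second sum, \eqref{eq:grad} gives $|\nabla f(e)|\le C|y-y'|$ whenever $|y'-e^-|\le2As$. Since $s<|\nabla f(e)|/\Lambda$ and $|\nabla f|\le Cn$, that sum is at most $C(W^2+1)/\Lambda$.

For an edge in the first sum, let $Q\ni e^-$ be the cube whose side is the largest dyadic number at most $\max(1,c|\nabla f(e)|)$, with $c$ small. Then $g_Q\le\ell_e\le Cs_Q/\Lambda\le s_Q/2$, so $L_Q\le2g_Q\mu_Q$ by \eqref{eq:equil}. The edges assigned to $Q$ thus contribute at most $Cs_QL_Q\le Cs_Q^2\mu_Q/\Lambda$. If $s_Q>1$, then \eqref{eq:grad} shows that $|y-y'|\ge s_Q$ for every $y$ counted in $\mu_Q$. Summing over the cubes of each size proves \eqref{eq:bad}.

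\textbf{6}. Pair \eqref{eq:decomp} with $f$, and split the edges as in \eqref{eq:bad}. Using Step 4 and $\sum z^0_e\le1$, we get
\[
W^2/2\le\Lambda M(\delta^2+1)+\frac M\Lambda(W^2+1)+C(1+W).
\]
Choosing $\Lambda$ to be a large multiple of $M$ gives $W\le M(\delta+1)$. Dividing $\Phi$ by its Lipschitz bound completes the proof.
\end{proof}

\begin{corollary}\label{cor:quad}
Let $\epsilon>0$ and $n\ge2$. Let $X$ be a compact metric space of diameter at most $n$ that is covered by $n$ balls of radius $1$. There is a map $\Phi$ from the probability measures on $X$ to a separable Hilbert space with
\[
\|\Phi\mu-\Phi\nu\|\le W_2(\mu,\nu)\le C_\epsilon n^\epsilon\big(\|\Phi\mu-\Phi\nu\|+1\big).
\]
\end{corollary}

\begin{proof}
Apply Matou\v sek's theorem to the centres of the balls, with $D\ge6/\epsilon$. Extend each coordinate by McShane's formula and normalize. We obtain a $1$-Lipschitz map $\iota:X\to\R^D$ with $\dist(x,y)\le C_\epsilon n^{\epsilon/2}(|\iota x-\iota y|+1)$. Its image lies isometrically in a torus whose side is a power of two at most $C_\epsilon n$. Every coupling of $\iota_\#\mu$ and $\iota_\#\nu$ lifts to a coupling of $\mu$ and $\nu$. It remains to apply Theorem~\ref{thm:quad} in dimension $D$.
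\end{proof}

\section{Conformal reduction and the embedding}\label{sec:conf}

We return to the parameters of Theorem~\ref{thm:main}. For a small dyadic number $h$ put
\[
R=h^{1+d/p},\qquad r=h^{1+d/2}.
\]
Let $X$ be a closed cube, and let $\lambda:X\to(0,\infty)$ be $1$-Lipschitz. Let $d_\lambda$ be the length metric on $X$ with line element $R^{-p/2}\lambda^{p/2-1}|dx|$. Write $W_\lambda$ for the quadratic Wasserstein distance of $d_\lambda$.

The next lemma says that $W_\lambda$ controls $W_p$ as soon as every ball of radius comparable to $\lambda$ holds enough mass. Its first step is an $L^\infty$ estimate in the spirit of \cite{BJR}.

\begin{lemma}\label{lem:conf}
Let $\mu,\nu$ be probability measures on $X$. Suppose that $\mu(B(z,C\lambda(z)))\ge c(R/\lambda(z))^p$ for every $z\in X$. Then $W_p(\mu,\nu)\le CR\,(1+W_\lambda(\mu,\nu))$.
\end{lemma}

\begin{proof}
Let $\sigma$ be optimal for $W=W_\lambda(\mu,\nu)$. Let $(x,y)$ lie in its support, and put $T=d_\lambda(x,y)$. Take a point $z$ on a $d_\lambda$-geodesic from $x$ to $y$, at distance $t\le T/2$ from the nearer endpoint. Put $a=(\lambda(z)/R)^{p/2}$.

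The ball in the hypothesis has $d_\lambda$-radius at most $Ca$ and mass at least $ca^{-2}$. By Chebyshev's inequality, the support of $\sigma$ contains a pair $(x',y')$ with both points within $d_\lambda$-distance $a'=C(1+W)a$ of $z$. Cyclical monotonicity gives
\[
T^2\le d_\lambda(x,y')^2+d_\lambda(x',y)^2\le(t+a')^2+(T-t+a')^2 .
\]
Hence $t\le Ca'$, that is, $a\ge ct/(1+W)$. The Euclidean speed of the geodesic at $z$ is $Ra^{2/p-1}$. Integrating in $t$, we obtain
\[
|x-y|\le CR(1+W)^{1-2/p}\,T^{2/p}.
\]
Raise this to the power $p$ and integrate against $\sigma$.
\end{proof}

\begin{proposition}[One scale]\label{prop:scale}
For every $\epsilon>0$ there is a map $F_h$ from $\mathcal M_m$ to the unit sphere of a separable Hilbert space such that
\[
\|F_h\mu-F_h\nu\|\le C\log(1/h)\,\frac{W_p(\mu,\nu)}r,\qquad\|F_h\mu-F_h\nu\|\le\tfrac14\ \Longrightarrow\ W_p(\mu,\nu)\le C_\epsilon h^{-\epsilon}R .
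\]
\end{proposition}

\begin{proof}
\textbf{1}. \emph{Truncation.} Let $R_*$ be the first dyadic number above $R^{-p/(m-p)}$, and let $X=[-R_*,R_*]^d$. Projection onto $X$ preserves $\mathcal M_m$ and does not increase $W_p$. It moves each member of $\mathcal M_m$ by at most $R$. So we may assume that all measures live on $X$. Their $p$-th moments are at most $1$, also along geodesics.

\textbf{2}. \emph{The random metric.} Consider the dyadic cubes $Q$ that meet $X$ and whose side satisfies
\[
h(1+\dist(0,Q))\le s_Q\le R_* .
\]
There are at most $C\log(1/h)$ possible sides, and at most $Ch^{-d}$ cubes of each side. Take smooth cutoffs $0\le\chi_Q\le1$, equal to $1$ within distance $s_Q$ of $Q$ and supported within distance $2s_Q$, with $|\nabla\chi_Q|\le C/s_Q$. Put
\[
a_Q=(s_Q/R)^p\int\chi_Q^p\,d\mu .
\]
With $\theta$ as in Section~\ref{sec:quad}, mark the cubes independently, each with probability $\cos^2\theta(a_Q)$. Let $\sP_\mu$ be the law of the marking $\omega$. Almost surely, marked cubes have $a_Q<2$ and unmarked cubes have $a_Q>1$. Define the $1$-Lipschitz function
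\[
\lambda_\omega(x)=\max\Big\{h(1+|x|),\ \max_{Q\text{ marked}}\big(s_Q-\dist(x,Q)\big)\Big\}.
\]

Suppose $\sP_\mu(\omega)>0$. Since $h^p=h^{-d}R^p$, we have
\begin{equation}\label{eq:lamp}
\int\lambda_\omega^p\,d\mu\le Ch^p+\sum_{Q\text{ marked}}R^pa_Q\le CR^ph^{-d}\log(1/h).
\end{equation}
Moreover $\lambda_\omega$ satisfies the hypothesis of Lemma~\ref{lem:conf}. Indeed, let $s$ be the first dyadic number strictly above $\lambda_\omega(z)$. If $s\le R_*$, the cube of side $s$ containing $z$ belongs to our family and is unmarked, so $a_Q>1$. If $s>R_*$, the ball $B(z,C\lambda_\omega(z))$ contains $X$.

\textbf{3}. \emph{The map.} The diameter and the unit covering number of $(X,d_{\lambda_\omega})$ are at most $h^{-C}$. So Corollary~\ref{cor:quad} gives maps $\Phi_\omega$ with
\[
\|\Phi_\omega\mu-\Phi_\omega\nu\|\le W_{\lambda_\omega}(\mu,\nu)\le C_\epsilon h^{-\epsilon}\big(\|\Phi_\omega\mu-\Phi_\omega\nu\|+1\big).
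\]
Let $F_h$ be the mixture of the $\Phi_\omega$ with weights $\sP_\mu$, as in Lemma~\ref{lem:mix}. If $\|F_h\mu-F_h\nu\|\le1/4$, then some $\omega$ with $\sP_\mu(\omega)>0$ has $\|\Phi_\omega\mu-\Phi_\omega\nu\|<1/2$. Lemma~\ref{lem:conf} then gives $W_p(\mu,\nu)\le C_\epsilon h^{-\epsilon}R$.

\textbf{4}. \emph{The Lipschitz bound.} Follow a $W_p$-geodesic of length $W$, and note that $R^{-2}h^{-d(1-2/p)}=r^{-2}$. If $\sP_{\mu_t}(\omega)>0$, H\"older's inequality and \eqref{eq:lamp} give
\[
\|\dot\Phi_\omega\|^2\le R^{-p}\int\lambda_\omega(y_t)^{p-2}|\xi|^2\,d\sigma\le C\log(1/h)\,W^2/r^2 .
\]
H\"older's inequality also gives
\[
|\dot a_Q|\le CR^{-1}a_Q^{1-1/p}\Big(\int_{\chi_Q(y_t)>0}|\xi|^p\,d\sigma\Big)^{1/p}.
\]
By independence, $I(\sP)\le C\sum_{a_Q\le2}\dot a_Q^2$. Apply H\"older's inequality over the at most $Ch^{-d}$ cubes of each side, whose cutoffs have bounded overlap. This gives $I(\sP)\le C\log(1/h)W^2/r^2$. Lemma~\ref{lem:mix} completes the proof.
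\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(i)$]
Let $h_k=2^{-k}$, and put $F=\bigoplus_{k\ge k_0}k^{-2}h_k^{1+d/2}F_{h_k}$. This map is Lipschitz for $W_p$. Given $\mu\ne\nu$ in $\mathcal M_m$, take the first $k\ge k_0$ with $C_\epsilon h_k^{1+d/p-\epsilon}<W_p(\mu,\nu)$. Since $W_p\le2$ on $\mathcal M_m$, the two sides are comparable. Proposition~\ref{prop:scale} gives
\[
\|F\mu-F\nu\|\ge\tfrac14k^{-2}h_k^{1+d/2}\ge c\,W_p(\mu,\nu)^{1/\alpha},
\]
provided $\epsilon$ is small in terms of $\alpha_{p,d}-\alpha$. The metric $\|F\mu-F\nu\|^\alpha$ is Hilbertian and separable, so it embeds isometrically in $L^q$. After rescaling, it satisfies \eqref{eq:lin}.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We prove more than Theorem~\ref{thm:main}$(ii)$: the upper bound on $F$ is needed only in terms of $W_\infty$.

\begin{theorem}\label{thm:sharp}
Let $d\ge2$, $1\le q<\infty$ and $0<\beta<1$. Let $F$ map the probability measures on a fixed cube into $L^q$, with $\|F\mu-F\nu\|\le W_\infty(\mu,\nu)^\beta$. Then for every large power of two $n$ there are $\mu,\nu$ such that
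\[
W_p(\mu,\nu)\ge c\,n^{-1-d/p}(\log n)^{-1/p},\qquad\|F\mu-F\nu\|\le C\big(n^{-1-d/2}\sqrt{\log n}\big)^\beta .
\]
\end{theorem}

\begin{proof}
The case $q=1$ reduces to $q=2$ with exponent $\beta/2$, because $\|\cdot\|_{L^1}^{1/2}$ is Hilbertian. So let $q>1$.

\textbf{1}. \emph{Two interlaced trees.} First let $d=2$, and write $\operatorname{val}$ for the $2$-adic valuation. To each site $j=(x,y)\in\{1,\dots,n-1\}^2$ attach the points $u_j=(x,y)$ and $v_j=(x-\frac12,y-\frac12)$. If $\operatorname{val}x<\operatorname{val}y$, draw a unit edge from $u_j$ to the left and a unit edge from $v_j$ to the right. Otherwise draw a unit edge from $u_j$ downward and one from $v_j$ upward.

The paths from the $u_j$ reach the axes, and we continue them along the axes to the root $(0,0)$. The paths from the $v_j$ reach the lines $x=n-\frac12$ and $y=n-\frac12$, and we continue them along these lines to the root $(n-\frac12,n-\frac12)$. This gives two trees $\mathcal T_-$ and $\mathcal T_+$. The edge drawn from $v_j$ could only cross the edge from $u_j$ that was not drawn. So the trees are at distance at least $1/2$.

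Let $N_e$ be the number of sites whose path uses the edge $e$. In both trees, the level $\max(\operatorname{val}x,\operatorname{val}y)$ of the site does not decrease along a path. Hence all paths that reach a site of level $i$ start in one dyadic square of side $2^{i+1}$. There are at most $2n^22^{-i}$ sites of level $i$, and there are $O(n)$ boundary edges. Thus $\sum_e\sqrt{N_e}\le Cn^2\log n$.

For $d\ge3$, place a copy of this picture over each point of $\{0,\dots,n-1\}^{d-2}$. Join the roots of each tree by reducing the coordinates $3,\dots,d$ to zero, one after another. Direction $i\ge3$ contains at most $2n^{d-i+1}$ edges, each with $N_e\le n^i$. In every dimension we therefore have $N\simeq n^d$ sites and
\begin{equation}\label{eq:treemass}
\sum_e\sqrt{N_e}\le Cn^d\log n .
\end{equation}

\textbf{2}. \emph{A torus of measures.} Let
\[
\Lambda=\Big\{k\in\Z^N:\sum_jk_j\in N\Z\Big\},\qquad\Omega=\R^N/\Lambda .
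\]
For $\theta\in\Omega$, let $t_j\in[0,1)$ be the fractional part of $\theta_j$, and let $\Sigma\in[0,N)$ represent $\sum_j\theta_j$ modulo $N$. Consider the measure that consists of:
\begin{itemize}
\item the constant linear density $\sqrt{N_e}$ on each edge $e$;
\item atoms of mass $N-\Sigma$ and $\Sigma$ at the roots of $\mathcal T_-$ and $\mathcal T_+$;
\item for each site, a \emph{turnstile} $t_j\delta_{u_j}+\delta_{(1-t_j)u_j+t_jv_j}+(1-t_j)\delta_{v_j}$.
\end{itemize}
A turnstile is the same measure at $t_j=0$ and at $t_j=1$. The total mass does not depend on $\theta$, and it is at most $Cn^d\log n$ by \eqref{eq:treemass}. Normalize the mass to $1$, and shrink the picture by a factor comparable to $1/n$ into the given cube. Call the result $\mu_\theta$.

For $\eta\in\R^N$, let $\phi_e(\eta)$ be the sum of $\eta_j$ over the sites whose path uses $e$. Put
\[
\|\eta\|_*=\max\Big\{\max_j|\eta_j|,\ \max_e\frac{|\phi_e(\eta)|}{\sqrt{N_e}},\ \frac{|\sum_j\eta_j|}{\sqrt N}\Big\}.
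\]
If $\Sigma$ does not wrap around along the segment from $\theta$ to $\theta+\eta$, then
\begin{equation}\label{eq:yes}
W_\infty(\mu_\theta,\mu_{\theta+\eta})\le C\|\eta\|_*/n .
\end{equation}
To see this, subdivide the segment so that $\|\eta\|_*\le1/2$ and no $\theta_j$ crosses an integer inside a step. Move the travelling atom of each turnstile directly. Slide the mass on each edge by $\phi_e(\eta)/\sqrt{N_e}$, away from the root in $\mathcal T_-$ and toward the root in $\mathcal T_+$. At every vertex, the mass that slides in minus the mass that slides out equals the change of the stationary atom there. So the pieces next to each vertex can be matched locally. No mass moves by more than $2\|\eta\|_*$ before the shrinking, which proves \eqref{eq:yes}.

Let $e_1$ be the first basis vector. If $\Sigma<N-1$, then $\mu_\theta$ and $\mu_{\theta+e_1}$ differ only by one unit of unnormalized mass at the two roots. Divide the union of their supports into two parts. The first consists of $\mathcal T_-$ and the travelling atoms with $t_j\le1/2$, and the second is the rest. The parts are at distance at least $c/n$, and one unit must pass from the first to the second. Hence
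\begin{equation}\label{eq:no}
W_p(\mu_\theta,\mu_{\theta+e_1})\ge c\,n^{-1}(n^d\log n)^{-1/p}.
\end{equation}

\textbf{3}. \emph{A cutoff.} Subtracting a constant, we may assume $\|F\|\le C$. Put $G(\theta)=\sin(\pi\Sigma/N)F(\mu_\theta)$. We claim that for all $\theta$ and $\eta$,
\begin{equation}\label{eq:Gholder}
\|G(\theta+\eta)-G(\theta)\|\le C(\|\eta\|_*/n)^\beta .
\end{equation}
Indeed, the sine factor changes by at most $\min(1,\pi\|\eta\|_*/\sqrt N)$, and $\sqrt N\ge cn$. If $\Sigma$ does not wrap around, use \eqref{eq:yes}. If it does, both sine factors are bounded by the same minimum.

Write $\|\cdot\|_q$ for the norm of $L^q(\Omega;L^q)$, with the Haar probability on $\Omega$. For an integer $L\ge1$, let $T_L$ be translation by $Le_1$. Let $P_L$ be convolution with the centred Gaussian whose coordinates are independent with standard deviation $\kappa L/\sqrt N$. Here $\kappa$ is a large constant. The norm $\|\cdot\|_*$ is the maximum of the moduli of $O(n^d)$ linear forms with unit coefficient vectors. So \eqref{eq:Gholder} and the Gaussian maximal inequality give
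\begin{equation}\label{eq:PG}
\|G-P_LG\|_q\le C(\kappa L\varepsilon)^\beta,\qquad\varepsilon=n^{-1-d/2}\sqrt{\log n}.
\end{equation}

\textbf{4}. \emph{The dual lattice.} The characters of $\Omega$ are indexed by the dual lattice $\Lambda^*$. Since $e_j-e_1\in\Lambda$, all coordinates of any $\xi\in\Lambda^*$ agree modulo $1$. If $t=\dist(\xi_1,\Z)$, it follows that $|\xi|^2\ge Nt^2$. Hence the multiplier of $P_L(\mathrm{Id}-T_L)$ has modulus at most
\[
2\pi Lt\,e^{-2\pi^2\kappa^2L^2t^2}\le1/\kappa .
\]
So this operator has norm at most $1/\kappa$ on $L^2(\Omega)$, and at most $2$ on $L^1(\Omega)$ and $L^\infty(\Omega)$. Fix $\delta>0$ with $2-\delta>2^\beta$. By the Riesz--Thorin theorem we can fix $\kappa=\kappa(q,\beta)$ so that its norm on $L^q(\Omega)$ is at most $\delta$. By Fubini's theorem the same bound holds on $L^q(\Omega;L^q)$.

\textbf{5}. \emph{Conclusion.} Put $\varphi(L)=\|G-T_LG\|_q$. All these operators commute, so
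\[
\|(\mathrm{Id}-T_L)^2G\|_q\le4\|G-P_LG\|_q+\delta\varphi(L).
\]
The identity $2(\mathrm{Id}-T_L)=(\mathrm{Id}-T_{2L})+(\mathrm{Id}-T_L)^2$ and \eqref{eq:PG} now give
\[
(2-\delta)\varphi(L)\le\varphi(2L)+C(L\varepsilon)^\beta .
\]
Iterate over $L=1,2,4,\dots$, as in Marchaud's inequality. Since $\varphi$ is bounded and $2-\delta>2^\beta$, we obtain $\varphi(1)\le C\varepsilon^\beta$.

The set $\{N/4\le\Sigma\le N/2\}$ has measure $1/4$. On it the sine factor is at least $1/2$, and it changes by at most $\pi/N$ under $T_1$. Hence some $\theta$ in this set satisfies
\[
\|F\mu_\theta-F\mu_{\theta+e_1}\|\le C\varepsilon^\beta+C/N\le C\varepsilon^\beta .
\]
The last inequality uses $d\ge2$. Together with \eqref{eq:no}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(ii)$]
The class $\mathcal M_m$ contains all measures on a cube inside the unit ball. Suppose \eqref{eq:lin} holds on a cube with some $\alpha>\alpha_{p,d}$. Choose $\beta$ with $\alpha_{p,d}<\beta<\min(\alpha,1)$. Since $W_p\le W_\infty$, Theorem~\ref{thm:sharp} applies to a multiple of $F$. It gives
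\[
n^{-1-d/p}(\log n)^{-1/p}\le C\big(n^{-1-d/2}\sqrt{\log n}\big)^\beta
\]
for arbitrarily large $n$. This contradicts $\beta>\alpha_{p,d}$.
\end{proof}

\begin{remark}
The normalization in \eqref{eq:lin} is immaterial. If $cW_p^a\le\|F\mu-F\nu\|\le CW_p^b$ with $0<b\le1$, the same argument gives $b/a\le\alpha_{p,d}$.
\end{remark}

\appendix

\section{Comparisons with the known embeddings}\label{app}

\emph{Transport maps.} Let $d\ge2$, and let $\mu\mapsto T_\mu\in L^p(\rho;\R^d)$ be any assignment with $(T_\mu)_\#\rho=\mu$, optimal or not. Its exponent is at most $1/p$. To see this we use the rotating pair of atoms familiar from \cite{MDC}. Let $\mu_t$ give mass $1/2$ to each of $\pm(\cos t,\sin t,0,\dots,0)$. Then $T_{\mu_t}=\epsilon_t(\cos t,\sin t,0,\dots,0)$ with signs $\epsilon_t$, and $\mu_\pi=\mu_0$ forces $\epsilon_\pi=-\epsilon_0$. Divide $[0,\pi]$ into $k\ge2$ equal steps. At one of these steps the sign changes on a set of measure at least $1/k$. There the maps are at distance at least $k^{-1/p}$, while $W_p\le\pi/k$.

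\emph{Improvement discussion.} This bound applies to the linearized optimal transport embedding for the cost $|x-y|^p$ in \cite{MT,LM}, whatever its sharp exponent may be. Since $\alpha_{p,d}>2/p$, Theorem~\ref{thm:main} more than doubles the best exponent available to any such embedding.

\emph{Sliced and kernel embeddings.} On $\mathcal M_m$, the sliced Wasserstein estimate of \cite{LM} corresponds to the exponent $(m-p)/(p(dm-1))$ for odd $d$, with $d+1$ in place of $d$ for even $d$. Their kernel mean estimate corresponds to a ratio of exponents below $1/(2p(d+1))$. Both tend to zero as $m\downarrow p$ or $d\to\infty$. Theorem~\ref{thm:main} shows that neither loss is intrinsic: the optimal exponent does not depend on $m>p$, and it stays above $2/p$ in every dimension.

\end{document}
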